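\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{protocol}[theorem]{Protocol}
\newcommand{\A}{\mathsf{A}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\Pc}{\mathsf{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Noise}{\mathsf{Noise}}
\newcommand{\Xor}{\mathsf{Xor}}
\newcommand{\Rep}{\mathsf{Rep}}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\score}{score}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\negl}{neg}

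\title{Channels of Small Quadratic Leakage and\\ Sharp Thresholds for Two-Party Differentially Private Computation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose two parties run a protocol with no inputs and output signs $O^\A,O^\B$ of correlation $\rho=\E[O^\A O^\B]$. The \emph{quadratic leakage} $\lambda_\A$ is the $L_2$ norm of $\A$'s best prediction of $O^\B$, and $\lambda_\B$ is defined symmetrically. Without cryptography, Cauchy--Schwarz forces $\rho\le\lambda_\A\lambda_\B$. We show that every inverse-polynomial violation of this inequality can be turned, in polynomial time, into oblivious transfer (OT). This holds both information theoretically and computationally. Haitner, Mazor, Shaltiel and Silbak [TCC '19] obtained OT when the agreement exceeds a large constant times the square of the log-ratio leakage. Our theorem replaces their worst-case leakage measure by an average-case one, and their constant by the exact threshold.

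We give three applications to two-party computational differential privacy. For XOR, we find the exact accuracy above which an $(\eps,\delta)$-private protocol implies OT. For AND, and every other task on one-bit inputs, we show that beating randomized response by a constant implies (non-uniform, infinitely-often) OT, addressing the open problem of Haitner et al. For the inner product of $n$-bit vectors, we show that additive error $c\,e^{-\eps}\sqrt n$ implies OT. This is optimal up to the universal constant $c$, and improves the $n^{1/6}$ bound of Haitner, Mazor, Silbak, Tsfadia and Yan (2025).
\end{abstract}

\section{Introduction}

Oblivious transfer (OT) suffices for all of secure computation \cite{GMW}, so it is natural to ask how weak a resource can be and still yield it. A basic example of such a resource is a pair of correlated bits, where each party also learns something about the other party's bit. Correlation helps the honest parties and leakage helps the adversary. A line of work \cite{DKS,DFMS,Wul,HMSS} gives conditions under which the correlation wins, but these conditions leave a range of parameters in which neither OT nor its impossibility was known.

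In this paper we measure leakage in a way that leaves no such range, and use the resulting theorem to determine when differentially private protocols require OT.

\subsection{Our Results}
We describe the information theoretic result first, then its computational counterpart, and then the applications.

\subsubsection{The Information Theoretic Setting}
A \emph{channel} $C=((V^\A,O^\A),(V^\B,O^\B))$ hands each party $\Pc$ a view $V^\Pc$, which determines an output $O^\Pc\in\{\pm1\}$. Its \emph{correlation} is $\rho=\E[O^\A O^\B]$. In the terminology of \cite{HMSS}, it has agreement $\alpha=\rho/2$.

\paragraph{Quadratic leakage (channels).}
We measure the mean square of a party's posterior bias about the other output.

\begin{definition}[Quadratic leakage, informal]
A channel has \emph{$(\lambda_\A,\lambda_\B)$-quadratic leakage} if
\[
\E\big[\E[O^\B\mid V^\A]^2\big]\le\lambda_\A^2\qquad\text{and}\qquad \E\big[\E[O^\A\mid V^\B]^2\big]\le\lambda_\B^2 .
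\]
\end{definition}

\paragraph{Channels of small quadratic leakage imply OT.}
Our main result, stated formally as Theorem~\ref{thm:main}, is the following.

\begin{theorem}[Small quadratic leakage implies OT, informal]\label{thm:mainInf}
A channel with $(\lambda_\A,\lambda_\B)$-quadratic leakage and correlation $\rho\ge\lambda_\A\lambda_\B+\gamma$ yields statistically secure semi-honest OT, in time polynomial in $1/\gamma$ and the security parameter.
\end{theorem}

\paragraph{Triviality of channels with large leakage.}
The threshold is exact.

\begin{theorem}[Triviality, informal]
Whenever $0\le\rho\le\lambda_\A\lambda_\B$, two parties with no setup can generate a channel with correlation $\rho$ and $(\lambda_\A,\lambda_\B)$-quadratic leakage.
\end{theorem}

\paragraph{Comparison with log-ratio leakage.}
The main theorem of Haitner, Mazor, Shaltiel and Silbak \cite{HMSS} gives OT from $(\eps,\delta)$-log-ratio leakage when $\delta\le\eps^2$ and $c_1\eps^2\le\alpha<1/8$, for an unspecified large constant $c_1$. Put
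\[
\Lambda(\eps,\delta)=\delta+(1-\delta)\tanh^2(\eps/2).
\]
Theorem~\ref{thm:mainInf} gives OT whenever $\rho>(1+\rho)^2\Lambda(\eps,\delta)$ (Proposition~\ref{prop:logratio}). This recovers their theorem with $c_1=2$. For $\delta=0$ and $\eps\to0$, it locates the threshold at $\alpha=(1/8+o(1))\eps^2$. Theorem~\ref{thm:mainInf} also handles channels whose log-ratio leakage is large or infinite.

A concrete example is the \emph{passive unfair noisy channel} \cite{DKS,DFMS}. This is a binary symmetric channel with error $p_1<1/2$, in which a curious party gets side information that lowers its error to $p_0$. Here $\rho=1-2p_1$ and $\lambda_\A=\lambda_\B=1-2p_0$, so we obtain OT whenever $p_1<2p_0(1-p_0)$. For all other parameters the channel is trivial \cite{DKS}.

\subsubsection{The Computational Setting}
The mean square of $\E[O^\B\mid V^\A]$ equals the maximum of $\E[2h(V^\A)O^\B-h(V^\A)^2]$ over all functions $h$. We define \emph{computational quadratic leakage} by restricting $h$ to polynomial-size circuits. No ideal channel has to be exhibited.

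\begin{theorem}[Protocols of small quadratic leakage imply OT, informal]
An efficient protocol with computational $(\lambda_\A,\lambda_\B)$-quadratic leakage and correlation $\rho\ge\lambda_\A\lambda_\B+1/\poly$ implies computationally secure OT.
\end{theorem}

All our computational results concern non-uniform adversaries. Unlike \cite{HMSS,HMSTY}, we do not treat security against uniform adversaries.

\subsubsection{Application: Two-Party Differentially Private Computation}
A protocol is $(\eps,\delta)$-\emph{computationally differentially private} (CDP) \cite{MPRV} if, against efficient tests, each party's view is $(\eps,\delta)$-private in the other party's input. We only assume this for semi-honest parties.

\paragraph{The XOR function.}
It was shown in \cite{HMSS} that an $(\eps,0)$-CDP protocol computing XOR with probability $1/2+\alpha$ implies OT if $\alpha\ge c_1\eps^2$ is noticeable. We find the exact threshold, for all $\eps$ and $\delta$.

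\begin{theorem}[XOR, informal]
An $(\eps,\delta)$-CDP protocol whose common output is the XOR of the inputs with probability at least $\frac12+\frac12\Lambda(\eps,\delta)+1/\poly$ implies OT. Probability $\frac12+\frac12\Lambda(\eps,\delta)$ is achievable with no assumptions.
\end{theorem}

\paragraph{The AND function.}
The corresponding question for AND is the first open problem in \cite{HMSS}. We answer it for constant parameters and infinitely-often OT, and the answer does not depend on the function being computed.

\begin{theorem}[One-bit inputs, informal]
Let $\eps>0$ be a constant. Every $(\eps,0)$-CDP protocol with one-bit inputs and a common output of constant length either implies non-uniform infinitely-often OT, or has its output distribution reproduced, up to $o(1)$, by randomized response. In particular, the former holds for any protocol that computes AND with success probability a constant above the information theoretic optimum.
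\end{theorem}

\paragraph{The inner product.}
Haitner, Mazor, Silbak, Tsfadia and Yan \cite{HMSTY} derive OT from $(\eps,1/(3n))$-CDP protocols that estimate the inner product over $\{\pm1\}^n$ within $O_\eps(n^{1/6})$ with probability $0.999$. They leave open the range between $n^{1/6}$ and $\sqrt n$. We close it.

\begin{theorem}[Inner product, informal]
There is a constant $c>0$ such that an $(\eps,c)$-CDP protocol in which one party learns the inner product within $c\,e^{-\eps}\sqrt n\ge1$, with probability $0.99$, implies OT. Error $O(e^{-\eps}\sqrt n+1)$ is achievable with no assumptions.
\end{theorem}

\subsection{Related Work}

\paragraph{Amplification of weak channels.}
Unfair noisy channels were introduced in \cite{DKS}. OT was obtained for part of their non-trivial range in \cite{DKS,DFMS}, and for more general channels with small statistical leakage in \cite{Wul}. For elastic channels, where only one party has an advantage, the whole non-trivial range was covered in \cite{CDLR}. The closest work to ours is \cite{HMSS}. We use their recursive form of Maurer's repetition protocol \cite{Mau}, and we finish by invoking a special case of their theorem, which in turn rests on \cite{Wul}.

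\paragraph{Minimal assumptions for differential privacy.}
The information theoretic limits are studied in \cite{MMPRTV} for the inner product, and in \cite{GMPS,KOV} for one-bit inputs. In particular, \cite{GMPS} determine the optimal accuracy for AND and XOR. OT was first derived from optimally accurate XOR protocols in \cite{GKMPS}. Infinitely-often key agreement follows from non-trivial XOR protocols by the dichotomy of \cite{HNOSS}, and our theorem on one-bit inputs borrows their idea of a nearly optimal efficient forecaster. Inner product protocols with error $o(\sqrt n)$ were known to imply key agreement \cite{HMST}, even with low success probability, a regime we do not treat. Our inner product protocol follows \cite{HMSTY} in injecting noise at hidden positions.

\paragraph{Tools from other areas.}
Comparing channels by $\chi^2$-information, one coordinate of a code at a time, is the ``less noisy'' method of \cite{MP,RP}. The two-copy symmetry we use is the Nishimori identity, and sums of squared covariances appear in the associated Griffiths inequalities \cite{MNC}. Iterating gates near an unstable fixed point is familiar from \cite{Val}. The simulator in our computational reduction is the boosting construction of \cite{TTV,JP}.

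\subsection*{Paper Organization}
Section~\ref{sec:tech} outlines the proofs and Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:amp} proves the amplification theorems, and Section~\ref{sec:dp} the applications. Two calculations are deferred to Appendix~\ref{sec:app}.

\section{Our Technique}\label{sec:tech}

\subsection{Usefulness of Quadratic Leakage}
Adding noise to one output lets us assume $\lambda_\A=\lambda_\B=\lambda$. We call $\rho-\lambda^2$ the \emph{gap}. When the parties multiply the outputs of $k$ calls, both $\rho$ and $\lambda^2$ are raised to the power $k$. So a constant gap can be turned into an arbitrarily large constant ratio $\rho/\lambda^2$, after which the repetition protocol of \cite{HMSS} applies. This simple observation already settles the case of constant parameters. For gap $\gamma$, however, it needs $k\approx1/\gamma$, and leaves a correlation that is exponentially small in $1/\gamma$.

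\subsection{The Amplification Protocol}
To keep the correlation from vanishing, we interleave products with repetitions. The difficulty is that one repetition step may lose more than the whole gap. We therefore analyze an entire tree of steps at once, by comparing it with the same tree run on a \emph{trivial} channel, in which the parties output independent biased signs.

The parties first add a lot of noise. This preserves $\rho/\lambda^2$, and makes all posteriors so small that only their second moment matters. We may then replace the adversary's view of each call by its view in the trivial channel. What remains of the gap is a slight tilt of the prior towards agreement.

Without the tilt, the gap of the tree is exactly zero, by symmetry. The derivative of the gap with respect to the tilt turns out to be a sum of squares. We choose a tree in which this sum grows by a factor of $5/4$ per round. After $\Theta(\log(1/\gamma))$ rounds the gap has grown from $\gamma$ to $\gamma^{0.95}$, while the second-order terms are still under control. We then start afresh with the new channel. The logarithms of the costs of these stages form a geometric series, so the total cost is polynomial.

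\subsection{The Computational Case}
Given a distinguisher, boosting produces an efficient predictor of the other party's output that this distinguisher cannot tell from the truth. Since the predictor is efficient, its norm is bounded by the computational leakage. It therefore defines an ideal channel to which the information theoretic theorem applies.

\subsection{Differentially Private Protocols Imply OT}
For XOR, privacy directly bounds the quadratic leakage. For general tasks on one-bit inputs, $\B$ outputs his best efficient forecast of a suitable function of $\A$'s view. If $\A$ cannot predict this forecast, Cauchy--Schwarz is violated. If she can, the protocol obeys the linear inequalities that characterize randomized response.

For the inner product, both parties publish their inputs with a small fraction of the coordinates flipped. They then hold two numbers whose difference is essentially the inner product of the two noise vectors. Privacy prevents each party from locating the other's flips, so neither can predict this difference.

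\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
A \emph{sign} is an element of $\{\pm1\}$. We write $\|X\|=\E[X^2]^{1/2}$, and $\clip$ denotes truncation to $[-1,1]$. Random variables have finite support. The security parameter is $\kappa$, and $\negl$ denotes a negligible function of it. Parameters that depend on $\kappa$ are polynomial-time computable unless stated otherwise. Real numbers are handled to polynomially many bits, and we ignore the exponentially small rounding errors.

A function is \emph{efficient} if it is computed by a family of polynomial-size circuits. A \emph{predictor} is a function into $[-1,1]$. For a predictor $h=h(V)$ and a target $Y\in[-1,1]$, let
\[
\score(h;Y)=\E[2hY-h^2]=\|Y\|^2-\|Y-h\|^2 .
\]
The maximum over all $h$ is $\|\E[Y\mid V]\|^2$. Clipping a function never lowers its score.

\subsection{Channels and Oblivious Transfer}
From now on, channel outputs may lie in $[-1,1]$. For a sign-valued channel we write $Z=O^\A O^\B$, and call $a=\E[Z\mid V^\Pc]$ the \emph{posterior} of $\Pc$. Since $\Pc$ knows its own output, $\|a\|$ is also the norm of the conditional expectation of the other party's output. A protocol with access to a channel is \emph{oblivious} if the honest parties use only the outputs of their calls. The views of the calls are still available to the adversary.

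A protocol is a \emph{semi-honest OT} if it computes one-out-of-two bit OT with negligible error, and each party's views are indistinguishable on any two input pairs that give this party the same input and output. It is secure \emph{on} an infinite set $\K\subseteq\mathbb N$ if this holds for $\kappa\in\K$, and \emph{infinitely-often} secure if such a $\K$ exists. For $\K=\mathbb N$, computational semi-honest OT implies OT against malicious parties \cite{IL,GMW}.

We use the following special case of \cite[Theorem 4.2]{HMSS}, obtained by taking $\alpha_{\max}=1/10$ and $\eps^2=\delta=\delta_0$ there.

\begin{theorem}[\cite{HMSS}, building on \cite{Wul}]\label{thm:hmss}
There are a constant $\delta_0>0$ and an oblivious polynomial-time protocol that is a statistically secure semi-honest OT, given any sign-valued channel with the following two properties. Its correlation is in $[0.1,0.2]$, and for both $\Pc$, the distributions $V^\Pc|_{Z=1}$ and $V^\Pc|_{Z=-1}$ have statistical distance at most $\delta_0$.
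\end{theorem}

\subsection{Two-Party Differential Privacy}

\begin{definition}[CDP]
A polynomial-time protocol with inputs in $\{\pm1\}^n$ is \emph{$(\eps,\delta)$-CDP} if for every efficient $D$ with values in $[0,1]$, all $y$, and all $x,x'$ differing in one coordinate, the views of the honest $\B$ satisfy
\[
\E[D(V^\B(x,y))]\le e^\eps\,\E[D(V^\B(x',y))]+\delta+\negl,
\]
and the symmetric condition holds for $\A$. The inputs may depend on $\kappa$.
\end{definition}

The next lemma is proved in Appendix~\ref{sec:app}.

\begin{lemma}[Privacy bounds quadratic leakage]\label{lem:dp}
Let $x$ be a uniform sign and $\tau=\tanh(\eps/2)$. Assume that $\E[D(V)\mid x=b]\le e^\eps\,\E[D(V)\mid x=-b]+\delta$ for both signs $b$ and all $D$ with values in $[0,1]$. Then:
\begin{enumerate}
\item $\E[D(V)(\tau+bx)]\ge-(1-\tau)\delta/2$ for all such $D$ and $b$.
\item $\score(h;x)\le\Lambda(\eps,\delta)$ for every predictor $h$ of $V$.
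\end{enumerate}
If the assumption holds for efficient $D$ up to a negligible term, then the conclusions hold for efficient $D$ and $h$ up to a negligible term.
\end{lemma}

\section{Amplification of Channels with Small Quadratic Leakage}\label{sec:amp}

\subsection{The Information Theoretic Setting}

\begin{definition}[Quadratic leakage and gap]
A channel has \emph{$(\lambda_\A,\lambda_\B)$-quadratic leakage} if $\|\E[O^\B\mid V^\A]\|\le\lambda_\A$ and $\|\E[O^\A\mid V^\B]\|\le\lambda_\B$. The \emph{gap} of a sign-valued channel $C$ is
\[
\gap(C)=\E[Z]-\max_{\Pc\in\{\A,\B\}}\|\E[Z\mid V^\Pc]\|^2 .
\]
\end{definition}

\begin{theorem}[Small quadratic leakage implies OT]\label{thm:main}
There is an oblivious polynomial-time protocol $\Delta$ with the following property. Let $\lambda_\A,\lambda_\B\in[0,1]$ and $\gamma>0$, and let $C$ be a channel with $(\lambda_\A,\lambda_\B)$-quadratic leakage and correlation $\rho\ge\lambda_\A\lambda_\B+\gamma$. Then $\Delta^C(1^\kappa,1^{\lceil1/\gamma\rceil},\lambda_\A,\lambda_\B)$ is a statistically secure semi-honest OT. If $\lambda_\A=\lambda_\B$, their value need not be supplied.
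\end{theorem}

We first record the converse.

\begin{theorem}[Triviality of channels with large leakage]
A channel generated by a protocol with no setup, and having $(\lambda_\A,\lambda_\B)$-quadratic leakage, has correlation at most $\lambda_\A\lambda_\B$. For $\lambda_\A,\lambda_\B\in[0,1]$, every correlation in $[0,\lambda_\A\lambda_\B]$ is attained by such a channel.
\end{theorem}
\begin{proof}
Given the transcript $T$ the views are independent. Hence $\E[O^\B\mid V^\A]=\E[O^\B\mid T]$, and likewise for $O^\A$. So $\rho=\E\big[\E[O^\A\mid T]\,\E[O^\B\mid T]\big]\le\lambda_\A\lambda_\B$. For the second part, let $\A$ and $\B$ output independent private signs, with means in $[0,\lambda_\B]$ and $[0,\lambda_\A]$ respectively.
\end{proof}

Recall that a sign-valued channel has \emph{$(\eps,\delta)$-log-ratio leakage} \cite{HMSS} if, for both $\Pc$, both signs $b$ and every set $\mathcal S$, we have $\Pr[V^\Pc\in\mathcal S\mid Z=b]\le e^\eps\Pr[V^\Pc\in\mathcal S\mid Z=-b]+\delta$. The following is proved in Appendix~\ref{sec:app}.

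\begin{proposition}\label{prop:logratio}
A channel with correlation $\rho\in[0,1)$ and $(\eps,\delta)$-log-ratio leakage has gap at least $(1-\rho)\big(\rho-(1+\rho)^2\Lambda(\eps,\delta)\big)$.
\end{proposition}

Theorem~\ref{thm:main} follows from two lemmas. In both, a \emph{gate protocol} is a composition of the three oblivious gates of Protocol~\ref{prot:gates} below, and its \emph{cost} is its expected number of calls to $C$.

\begin{lemma}[Gap amplification]\label{lem:amp}
There is a constant $\gamma_0\in(0,1)$ such that the following holds for all $0<\gamma\le\gamma_0$. If $\gap(C)\ge\gamma$, then a gate protocol of cost at most $\gamma^{-10}$ yields a channel of gap at least $\gamma^{0.95}$. The protocol can be computed efficiently from $\gamma$ and an estimate of $\rho$ within $\gamma^2/100$.
\end{lemma}

\begin{lemma}[Constant gap]\label{lem:const}
If $\gap(C)\ge\gamma_0$, then a gate protocol of constant cost yields a channel satisfying the requirements of Theorem~\ref{thm:hmss}. The protocol can be computed from an estimate of $\rho$ with sufficiently small constant error.
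\end{lemma}

We prove the lemmas in the next subsections, after deducing the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By symmetry assume $\lambda_\A\ge\lambda_\B$. Since $\lambda_\B\ge\rho\ge\gamma$, the ratio $s=\lambda_\B/\lambda_\A$ lies in $[\gamma,1]$. Party $\B$ multiplies his output by $s$. The resulting channel has $(\lambda_\B,\lambda_\B)$-quadratic leakage and correlation $s\rho\ge\lambda_\B^2+\gamma^2$. Each party now privately rounds its output to a sign with the same expectation. This changes neither the correlation nor the leakage, so the gap is at least $\gamma_1=\gamma^2$.

As long as $\gamma_i<\gamma_0$, the parties apply Lemma~\ref{lem:amp} to the current channel and set $\gamma_{i+1}=\gamma_i^{0.95}$. They then apply Lemma~\ref{lem:const} and Theorem~\ref{thm:hmss}. Costs multiply, so one call to the final channel costs
\[
O\Big(\prod_i\gamma_i^{-10}\Big)=O\big(\gamma_1^{-200}\big).
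\]
Before each stage, the parties estimate the current correlation by opening the outputs of $\poly(\kappa/\gamma)$ fresh calls. By Hoeffding's bound, all the estimates are accurate except with negligible probability. These calls are independent of all later ones.

To make the running time strictly polynomial, abandon any execution of a gate protocol that exceeds twice its cost bound, and retry up to $\kappa$ times. All tries fail with probability at most $2^{-\kappa}$. By Claim~\ref{clm:gates}(2), this rule neither changes the distribution of the kept part of the successful try, nor reveals anything about it.
\end{proof}

\subsubsection{The Gates}

\begin{protocol}[Gates over a sign-valued channel $C$]\label{prot:gates}\leavevmode
\begin{itemize}
\item $\Noise_t$: Call $C$ once. Each party multiplies its output by an independent private sign of mean $t$.
\item $\Xor$: Call $C$ twice. Each party outputs the product of its two outputs.
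\item $\Rep$: Call $C$ twice. $\A$ sends the product of her two outputs, and $\B$ says whether it equals the product of his. If so, each party outputs its first output. Otherwise the attempt is rejected and the parties start over.
\end{itemize}
\end{protocol}

In an execution of a gate protocol, call everything that happens inside rejected attempts \emph{discarded}, and the rest \emph{kept}. A \emph{tree} is a gate protocol that uses only $\Xor$ and $\Rep$. Its \emph{leaves} are its kept calls.

\begin{claim}\label{clm:gates}\leavevmode
\begin{enumerate}
\item $\Noise_t$ has correlation $t^2\rho$, and multiplies each posterior by $\pm t$. $\Xor$ has correlation $\rho^2$, and its posterior is the product of two independent posteriors. $\Rep$ has correlation $2\rho/(1+\rho^2)=\tanh(2\artanh\rho)$ and cost at most $4$.
\item The discarded part is independent of the kept part, and determines the number of calls.
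\item For a tree with $M$ leaves there are a subgroup $\G\le\{\pm1\}^M$ and a product of coordinates $\varphi$, non-constant on $\G$, such that the following holds. The leaves are distributed as $M$ independent calls conditioned on $z\in\G$, where $z_j$ is the value of $Z$ in the $j$th leaf. The tree's own $Z$ equals $\varphi(z)$. The kept part of a party's view is determined by its views of the leaves.
\end{enumerate}
\end{claim}
\begin{proof}
An attempt of $\Rep$ is accepted exactly when the two calls have equal $Z$, which has probability $(1+\rho^2)/2$. Item 1 follows.

Item 2 holds by induction. Rejected attempts are independent of the accepted one, and acceptance is an event in the kept parts of the two calls. The number of kept calls is fixed.

Item 3 also holds by induction. For $\Xor$, take $\G=\G_1\times\G_2$ and $\varphi=\varphi_1\varphi_2$. For $\Rep$, take the subgroup of $\G_1\times\G_2$ on which $\varphi_1=\varphi_2$, and $\varphi=\varphi_1$. In an accepted attempt, $\A$'s message equals the product of either party's outputs, so both parties already know it.
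\end{proof}

By item 2, we may ignore the discarded part when computing posteriors.

\subsubsection{Comparing Views}
Let $z$ be a sign, and let $V$ have distribution $P_+$ or $P_-$ according to $z$. Put $Q=(P_+-P_-)/2$ and $P_\zeta=(P_++P_-)/2+\zeta Q$. Thus $P_\zeta$ is the distribution of $V$ when $z$ has mean $\zeta$. For $|\zeta|<1$ define
\[
g(\zeta)=\sum_v\frac{Q(v)^2}{P_\zeta(v)} .
\]
This function depends only on $P_+$ and $P_-$. It determines how much $V$ helps in predicting any other sign.

\begin{lemma}\label{lem:gain}\leavevmode
\begin{enumerate}
\item Let $Z$ be a sign, and assume that $V$ is independent of $(Z,U)$ given $z$. Then
\[
\|\E[Z\mid U,V]\|^2-\|\E[Z\mid U]\|^2=\E\big[\Cov(Z,z\mid U)^2\,g(\E[z\mid U])\big],
\]
where the integrand is zero when $U$ determines $z$.
\item Let $z$ have mean $r\in(-1,1)$, and let $a=\E[z\mid V]$. Then $Q(v)=P_r(v)(a(v)-r)/(1-r^2)$. If moreover $|a|\le t\le1/10$ always, then for all $\zeta$,
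\[
(1-3t)\Var(a)\le g(\zeta)\le(1+3t)\Var(a).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For item 1, fix $U$, and let $\mu$ and $\zeta$ be the conditional means of $Z$ and $z$. Then $\Pr[V=v]=P_\zeta(v)$, and $\E[(Z-\mu)\mathbf 1_{V=v}]=\Cov(Z,z)\,Q(v)$. So the variance of $\E[Z\mid V]$ is $\Cov(Z,z)^2g(\zeta)$. Now average over $U$.

For item 2, Bayes' rule gives $P_\pm=P_r\cdot(1\pm a)/(1\pm r)$, which yields the formula for $Q$. If $|a|\le t$ then also $|r|\le t$, so $P_\zeta/P_r$ lies between $\frac{1-t}{1+t}$ and $\frac{1+t}{1-t}$. Hence $g(\zeta)/\Var(a)$ lies between $\frac{1-t}{1+t}\ge1-3t$ and $\frac{1+t}{(1-t)(1-t^2)^2}\le1+3t$.
\end{proof}

\subsubsection{Gap Amplification}
We now prove Lemma~\ref{lem:amp}. Throughout, $\gamma$ is sufficiently small, and asymptotic notation hides absolute constants.

Applying $\Xor$ and then $\Rep$ twice maps the correlation $\rho$ to $\tanh(4\artanh(\rho^2))$. This map sends $0.25$ below $0.246$ and $0.26$ above $0.264$. Fix one of its fixed points $\rho_*\in(0.25,0.26)$, which is an algebraic number. Note that $0.25<\artanh\rho_*<0.27$.

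\begin{protocol}[Gap amplification]\label{prot:amp}\leavevmode

\noindent\emph{Parameters:} Let $\ell$ be the least power of two with $\ell\ge\gamma^{-4}$, and let $d=\lfloor\log_{64}(1/\gamma)\rfloor$. Define $\beta>0$ by $\beta^2=\tanh(\artanh(\rho_*)/\ell)$. Using the estimate of $\rho$, choose $t>0$ such that $r=t^2\rho$ satisfies
\[
1+\gamma/4\le r/\beta^2\le1+\gamma/2 .
\]
\emph{Operation:}
\begin{enumerate}
\item Apply $\Noise_t$ to $C$, obtaining a channel $C_0$.
\item Apply $\Rep$ successively $\log_2\ell$ times.
\item For $d$ rounds, apply $\Xor$, then $\Rep$, then $\Rep$.
\end{enumerate}
\end{protocol}

Since $\rho\ge\gamma$, the estimate has relative error at most $\gamma/100$, which suffices to choose $t$. Steps 2 and 3 form a tree $(\G,\varphi)$ over $C_0$, with $M=\ell\,8^d$ leaves and cost at most $\ell^2\,32^d\le\gamma^{-10}$. We have $1/5\le\ell\beta^2\le1/3$, and
\begin{equation}\label{eq:small}
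\beta^2\le r\le t^2\le2\beta^2/\gamma\le\gamma^3 .
\end{equation}
Let $\theta=\artanh r-\artanh\beta^2$. Then $\gamma\beta^2/4\le\theta\le\gamma\beta^2$, and so
\begin{equation}\label{eq:theta}
\gamma/20\le\theta\ell\le\gamma,\qquad\theta M\le\gamma\,8^d\le\sqrt\gamma .
\end{equation}

\paragraph{The reference experiment.}
Let $\pi$ be the distribution on $\{\pm1\}^M$ with independent coordinates of mean $\beta$. Draw $\sigma,\sigma'$ independently from $\pi$, conditioned on their coordinatewise product $z=\sigma\sigma'$ lying in $\G$. Put $Z=\varphi(z)$, and write $\E_0$ for expectation in this experiment. It describes the tree run on the trivial channel whose outputs are independent signs of mean $\beta$, with $\sigma$ as one party's view.

The coset $S=\sigma\G$ has probability proportional to $\pi(S)^2$. Given $S$, the vectors $\sigma$ and $\sigma'$ are independent with distribution $\pi(\cdot\mid S)$. Write $\langle\cdot\rangle$ for expectation under $\pi(\cdot\mid S)$, and let $m=\langle\varphi\rangle$. Since $\varphi$ is non-constant on each coset, $|m|<1$. As $Z=\varphi(\sigma)\varphi(\sigma')$, the posterior is $a_0=\E_0[Z\mid\sigma]=\varphi(\sigma)m$, and
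\begin{equation}\label{eq:sym}
\E_0[Z]=\E_0[Za_0]=\E_0[a_0^2]=\E_0[m^2].
\end{equation}
Define the \emph{sensitivity} of the tree to be
\[
J=\sum_{j=1}^M\E_0\big[c_j^2\big],\qquad\text{where } c_j=\langle\varphi\sigma_j\rangle-\langle\varphi\rangle\langle\sigma_j\rangle .
\]
Finally, let $\E_\theta$ denote expectation after reweighting the experiment by $w=e^{\theta\sum_jz_j}/\E_0[e^{\theta\sum_jz_j}]$, and let $a_\theta=\E_\theta[Z\mid\sigma]$.

The analysis consists of three claims.

\begin{claim}[Comparison]\label{clm:compare}
The gap of Protocol~\ref{prot:amp} is at least $\E_\theta[Z]-\E_\theta[a_\theta^2]$.
\end{claim}

\begin{claim}[Perturbation]\label{clm:perturb}
$\E_\theta[Z]-\E_\theta[a_\theta^2]\ge\theta J-O((\theta M)^2)$.
\end{claim}

\begin{claim}[Growth]\label{clm:growth}
$J\ge\frac{\ell}{3}(5/4)^d$.
\end{claim}

\begin{proof}[Proof of Lemma~\ref{lem:amp}]
By the three claims and \eqref{eq:theta}, the gap is at least $\frac{\gamma}{60}(5/4)^d-O(\gamma)$. Since $\log_{64}(5/4)>0.053$, this is $\Omega(\gamma^{0.947})-O(\gamma)$. It exceeds $\gamma^{0.95}$ when $\gamma$ is small enough.
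\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:compare}]
A sign of mean $r$ takes the value $b$ with probability proportional to $e^{b\artanh r}$. So under $\E_\theta$, the vector $z$ is distributed as independent signs of mean $r$ conditioned on $\G$. By Claim~\ref{clm:gates}(3), this is its distribution in the real protocol. In particular, the real correlation is $\E_\theta[Z]$.

Fix a party. Given $z$, its real views of the leaves are independent, and the $j$th has the distribution of a view of $C_0$ given $Z=z_j$. Let $g$ be the function of Lemma~\ref{lem:gain} for this pair of distributions. Given $z$, the $\sigma_j$ are also independent, and their conditional distributions do not depend on $\theta$. Let $g_0$ be the function for this second pair.

The posterior in $C_0$ is bounded by $t$, and its second moment is at most $t^2(\rho-\gamma)\le r(1-\gamma)$. The posterior in one call to the trivial channel is $\beta\sigma_j$. It is also bounded by $t$, and has variance $\beta^2(1-\beta^2)$. By Lemma~\ref{lem:gain}(2) and \eqref{eq:small}, for every $\zeta$,
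\[
g(\zeta)\le(1+3t)(1-\gamma)(1+\gamma/2)\beta^2\le(1-3t)(1-\beta^2)\beta^2\le g_0(\zeta).
\]
The middle inequality holds because $t\le\gamma^{3/2}$ and $\beta^2\le\gamma^3$.

Now replace the real views by the $\sigma_j$, one leaf at a time, keeping the distribution of $z$ fixed. Apply Lemma~\ref{lem:gain}(1) with $U$ consisting of the current views of all the other leaves. It shows that no replacement decreases the second moment of the posterior of $Z$. After the last replacement, this second moment is $\E_\theta[a_\theta^2]$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:perturb}]
Let $\Theta=\theta M\le1$. Pointwise,
\[
w=1+\theta\sum_j(z_j-\E_0[z_j])+O(\Theta^2),
\]
and in particular $w=1+O(\Theta)$. Therefore $a_\theta-a_0=\E_0[w(Z-a_0)\mid\sigma]/\E_0[w\mid\sigma]=O(\Theta)$.

Put $F=Z-2Za_0+a_0^2$. Since $\E_\theta[Za_0]=\E_\theta[a_\theta a_0]$,
\[
\E_\theta[Z]-\E_\theta[a_\theta^2]=\E_\theta[F]-\E_\theta[(a_\theta-a_0)^2]=\E_0[wF]-O(\Theta^2).
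\]
By \eqref{eq:sym}, $\E_0[F]=0$. As $|F|\le4$, it follows that $\E_0[wF]=\theta\sum_j\E_0[Fz_j]+O(\Theta^2)$.

It remains to compute $\E_0[Fz_j]$. Given $S$, the independence of $\sigma$ and $\sigma'$ shows that $Zz_j$, $Za_0z_j$ and $a_0^2z_j$ have respective expectations
\[
\langle\varphi\sigma_j\rangle^2,\qquad m\langle\sigma_j\rangle\langle\varphi\sigma_j\rangle,\qquad m^2\langle\sigma_j\rangle^2 .
\]
Hence $\E_0[Fz_j\mid S]=c_j^2$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:growth}]
Consider a gate applied to two copies of a tree whose reference experiment has correlation $q$ and sensitivity $J$. Let $S_1,S_2$ be the cosets in two independent reference experiments for these copies, and let $m_1,m_2$ be the corresponding means. By \eqref{eq:sym}, $\E[m_i^2]=q$. By symmetry between the copies, it suffices to follow a leaf $j$ of the first copy. Let $c_j$ be its covariance in that copy.

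\emph{The $\Xor$ gate.} The new coset is $S_1\times S_2$, and the new covariance is $m_2c_j$. So the new sensitivity is $2qJ$.

\emph{The $\Rep$ gate.} The new coset is specified by $S_1$, $S_2$ and the sign $s=\varphi_1\varphi_2$. Its $\pi$-measure is $\pi(S_1)\pi(S_2)(1+sm_1m_2)/2$. Squaring and normalizing, the probability of $(S_1,S_2,s)$ is
\[
\Pr[S_1]\Pr[S_2]\cdot\frac{(1+sm_1m_2)^2}{2(1+q^2)} .
\]
On this coset $\varphi=\varphi_1=s\varphi_2$, so the two copies do play symmetric roles. The distribution of the first copy is $\pi(\cdot\mid S_1)$ reweighted by $1+sm_2\varphi_1$. The new mean of $\varphi_1$ is therefore $m=(m_1+sm_2)/(1+sm_1m_2)$, which satisfies
\[
1-m^2=\frac{(1-m_1^2)(1-m_2^2)}{(1+sm_1m_2)^2}.
\]
The conditional mean of $\sigma_j$ given $\varphi_1$ is an affine function of the sign $\varphi_1$, and the reweighting does not change it. The covariance of $\sigma_j$ and $\varphi_1$ is the slope of this function times the variance of $\varphi_1$. So the new covariance is $c_j(1-m_2^2)/(1+sm_1m_2)^2$, and leaf $j$ contributes
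\[
\E\sum_{s=\pm1}\frac{c_j^2(1-m_2^2)^2}{2(1+q^2)(1+sm_1m_2)^2}
\ \ge\ \frac{\E[c_j^2]\,\E[(1-m_2^2)^2]}{1+q^2}
\ \ge\ \E[c_j^2]\,\frac{(1-q)^2}{1+q^2}.
\]
Both inequalities follow from convexity. As $(1-q)^2/(1+q^2)\ge1-2q$, the new sensitivity is at least $2(1-2q)J$.

\emph{The whole tree.} A single leaf has sensitivity $(1-\beta^2)^2$. The correlations entering the gates of Step 2 are $q_i=\tanh(2^i\artanh(\rho_*)/\ell)$ for $0\le i<\log_2\ell$, and they sum to less than $0.27$. So Step 2 ends with correlation $\rho_*$, and with sensitivity at least $\ell(1-\beta^2)^2(1-0.54)\ge\ell/3$.

Every round of Step 3 starts and ends with correlation $\rho_*$. Its two $\Rep$ gates see correlations $\rho_*^2$ and at most $2\rho_*^2$. So it multiplies the sensitivity by at least
\[
2\rho_*\cdot2(1-2\rho_*^2)\cdot2(1-4\rho_*^2)\ge2\cdot0.8648\cdot0.7296>5/4.\qedhere
\]
\end{proof}

\subsubsection{From Channels with Constant Gap to OT}

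\begin{proof}[Proof of Lemma~\ref{lem:const}]
Fix powers of two $k$ and $\ell$ with $(1-\gamma_0)^k\le\delta_0^2$ and $\ell\ge20\gamma_0^{-k}$. Apply $\Xor$ successively $\log_2k$ times. The correlation becomes $\rho^k\ge\gamma_0^k$, and each posterior has second moment at most $(\rho-\gamma_0)^k\le\delta_0^2\rho^k$.

Next apply $\Noise_t$, with $t$ chosen so that $r=t^2\rho^k$ satisfies $0.12\le\ell r\le0.18$. Then $t\le1/10$, and each posterior is bounded by $t$ and has second moment at most $\delta_0^2r$. By Lemma~\ref{lem:gain}(2), $g\le1.3\,\delta_0^2r$ for both parties.

Finally apply $\Rep$ successively $\log_2\ell$ times. The correlation becomes $\rho'=\tanh(\ell\artanh r)\in[0.1,0.2]$. Reveal a party's views of the $\ell$ leaves one at a time. Covariances of signs are bounded by $1$, so Lemma~\ref{lem:gain}(1) shows that the final posterior $a$ has
\[
\Var(a)\le1.3\,\delta_0^2\,\ell r\le\delta_0^2/4 .
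\]
By the formula for $Q$ in Lemma~\ref{lem:gain}(2), the statistical distance between $V^\Pc|_{Z=1}$ and $V^\Pc|_{Z=-1}$ is $\E|a-\rho'|/(1-\rho'^2)\le\delta_0$.
\end{proof}

\subsection{The Computational Setting}

\begin{definition}[Computational quadratic leakage]
A protocol with no private inputs and outputs in $[-1,1]$ has \emph{computational $(\lambda_\A,\lambda_\B)$-quadratic leakage on $\K$} if, for every efficient predictor $h$ and all large enough $\kappa\in\K$,
\[
\score(h(V^\A);O^\B)\le\lambda_\A(\kappa)^2\qquad\text{and}\qquad\score(h(V^\B);O^\A)\le\lambda_\B(\kappa)^2 .
\]
\end{definition}

Scores are at most $1$, so we may assume $\lambda_\A,\lambda_\B\le1$.

\begin{theorem}[Small computational quadratic leakage implies OT]\label{thm:comp}
Let $\K\subseteq\mathbb N$ be infinite and let $\gamma=1/\poly(\kappa)$. Assume that a polynomial-time protocol $\Pi$ has computational $(\lambda_\A,\lambda_\B)$-quadratic leakage on $\K$, and correlation $\rho\ge\lambda_\A\lambda_\B+\gamma$ for all large $\kappa\in\K$. Then there is a semi-honest OT that is computationally secure on $\K$. The same holds if $\Pi,\lambda_\A,\lambda_\B$ depend on polynomial-size advice, in which case so does the OT protocol.
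\end{theorem}

\begin{proof}
Round the outputs to signs. This preserves the hypothesis, since a party's rounding coins can be fixed inside a predictor. Put $\lambda'_\Pc=\min\{1,\lambda_\Pc+\gamma/8\}$, so that $\lambda'_\A\lambda'_\B\le\lambda_\A\lambda_\B+\gamma/3$. Run the protocol $\Delta$ of Theorem~\ref{thm:main} with parameters $\gamma/2,\lambda'_\A,\lambda'_\B$, answering each call by a fresh execution of $\Pi$. Let $T=\poly(\kappa)$ bound the number of calls. We prove security against $\A$; the argument for $\B$ is symmetric.

\emph{A simulator.} Fix a polynomial $s$ and an inverse polynomial $\eta\le\gamma^2/200$. We construct an efficient predictor $u$ of $V^\A$ such that
\begin{equation}\label{eq:sim}
|\E[h\cdot(O^\B-u)]|\le\eta\quad\text{for $h=u$, and for every predictor $h$ of $V^\A$ of size $s$.}
\end{equation}
Start from $u=0$. While some $h$ violates \eqref{eq:sim}, replace $u$ by $\clip(u\pm\eta h)$, with the sign of the violation. Each step lowers $\|O^\B-u\|^2$ by at least $\eta^2$, so there are at most $\eta^{-2}$ steps. Each step adds polynomially many gates, as the current value of $u$ is computed only once.

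\emph{An ideal channel.} Let $\widetilde C$ give $\A$ her real view and output. Let it give $\B$ only a sign $\widetilde O^\B$, drawn with conditional mean $u(V^\A)$. Taking $h=u$ in \eqref{eq:sim}, we get for large $\kappa\in\K$ that
\[
\|u\|^2\le\score(u;O^\B)+2\eta\le\lambda_\A^2+2\eta .
\]
Taking $h$ to be a function of $O^\A$ shows that $(O^\A,\widetilde O^\B)$ and $(O^\A,O^\B)$ have statistical distance at most $\eta/2$. So $\widetilde C$ has correlation at least $\rho-\eta$. Moreover, the score for $O^\A$ of any predictor of $\B$'s output changes by at most $2\eta$. Such a predictor is efficient, so $\|\E[O^\A\mid\widetilde O^\B]\|^2\le\lambda_\B^2+3\eta$. Thus $\widetilde C$ has $(\lambda'_\A,\lambda'_\B)$-quadratic leakage and correlation at least $\lambda'_\A\lambda'_\B+\gamma/2$. By Theorem~\ref{thm:main}, $\Delta^{\widetilde C}$ is a statistically secure OT.

\emph{A hybrid argument.} Since $\Delta$ is oblivious, $\A$'s view and both outputs are computed efficiently from the inputs, the coins of $\Delta$, and $T$ independent samples of $(V^\A,O^\B)$. Fix an efficient test of this data. Replace the samples by samples of $(V^\A,\widetilde O^\B)$, one at a time. After fixing everything except the sample being replaced, the test has the form $h_0(V^\A)+O^\B h(V^\A)$. Here $h$ is a predictor whose size is bounded by a polynomial that does not depend on $u$, and we take $s$ to be at least this polynomial. By \eqref{eq:sim}, all the replacements together change the expectation of the test by at most $T\eta$.

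It follows that the correctness error of the real protocol, and the advantage of any fixed efficient distinguisher, are at most $2T\eta+\negl$ for large $\kappa\in\K$. This holds for every small enough inverse polynomial $\eta$, so both are negligible on $\K$.
\end{proof}

\section{Characterization of Two-Party Differentially Private Computation}\label{sec:dp}

We encode bits as signs, so XOR becomes multiplication. In \emph{randomized response}, a party announces its input multiplied by an independent sign of mean $\tau=\tanh(\eps/2)$. This is $\eps$-private, since $(1+\tau)/(1-\tau)=e^\eps$.

\subsection{The XOR Functionality}

\begin{theorem}
Let $\Pi$ be an $(\eps,\delta)$-CDP protocol on inputs $x,y\in\{\pm1\}$, in which both parties obtain the same output $O\in\{\pm1\}$. Assume that on uniform inputs $\Pr[O=xy]=\frac12+\alpha$, where $2\alpha\ge\Lambda(\eps,\delta)+\gamma$ and $\gamma=1/\poly(\kappa)$. Then OT exists. Conversely, $2\alpha=\Lambda(\eps,\delta)$ is achievable with information theoretic privacy.
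\end{theorem}
\begin{proof}
Run $\Pi$ on uniform inputs, and let $O^\A=x$ and $O^\B=yO$. The correlation is $2\alpha$. By Lemma~\ref{lem:dp}, every efficient predictor of $V^\B$ has score at most $\Lambda(\eps,\delta)+\negl$ for $x$. The same bound holds for $\A$, because she knows $O$ and $\score(h;yO)=\score(hO;y)$. Apply Theorem~\ref{thm:comp} with $\lambda_\A^2=\lambda_\B^2=\Lambda(\eps,\delta)+\gamma/2$.

For the converse, the parties toss a public coin. With probability $\delta$ they announce their inputs, and otherwise they use randomized response. The output is the product of the two announcements, so $2\alpha=\delta+(1-\delta)\tau^2$.
\end{proof}

\subsection{The AND Functionality and Other Tasks on One-Bit Inputs}
In a \emph{randomized response protocol}, both parties use randomized response, and the common output is sampled publicly from a distribution determined by the two announcements.

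\begin{theorem}\label{thm:and}
Let $\eps>0$ be a constant and $\mathcal O$ a fixed finite set. Let $\Pi$ be an $(\eps,0)$-CDP protocol on inputs $x,y\in\{\pm1\}$, in which both parties obtain the same output $O\in\mathcal O$. Then at least one of the following holds.
\begin{enumerate}
\item There are randomized response protocols $R_\kappa$ such that, for all $x,y$, the statistical distance between the outputs of $\Pi(1^\kappa)$ and $R_\kappa$ on $(x,y)$ tends to zero.
\item There is an infinitely-often secure semi-honest OT, whose parties use polynomial-size advice.
\end{enumerate}
\end{theorem}

Randomized response protocols are information theoretically $\eps$-private. So item 2 holds whenever $\Pi$ computes AND with success probability exceeding the information theoretic optimum by a constant. The theorem rests on the following lemma.

\begin{lemma}\label{lem:sign}
Consider a polynomial-time protocol with no private inputs, in which $\A$ computes $f\in[-1,1]$ and $\B$ computes $g\in[-1,1]$. Assume that $\E[D(V^\B)f]\ge-\negl$ and $\E[D(V^\A)g]\ge-\negl$ for every efficient $D$ with values in $[0,1]$. If $\E[fg]\le-\gamma$ for a constant $\gamma>0$ and infinitely many $\kappa$, then item 2 of Theorem~\ref{thm:and} holds.
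\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:and}]
Run $\Pi$ on uniform inputs. For $o\in\mathcal O$ and signs $s,s'$, let
\[
c_o(s,s')=\E\big[\mathbf 1_{O=o}\,(1+sx/\tau)(1+s'y/\tau)\big].
\]
Then $\sum_oc_o(s,s')=1$. For signs $x,x'$ we have $\sum_s\frac{1+\tau sx}{2}(1+sx'/\tau)=2\cdot\mathbf 1_{x=x'}$, and therefore
\[
\Pr[O=o\mid x,y]=\sum_{s,s'}\frac{1+\tau sx}{2}\cdot\frac{1+\tau s'y}{2}\cdot c_o(s,s').
\]
The first two factors are the probabilities of announcing $s$ and $s'$ in randomized response.

Suppose that the negative parts of all the $c_o(s,s')$ tend to zero. On announcements $s,s'$, let $R_\kappa$ output $o$ with probability proportional to $\max\{c_o(s,s'),0\}$. This gives item 1.

Otherwise, some fixed $c_o(s,s')$ is below a negative constant for infinitely many $\kappa$. Put $f=\mathbf 1_{O=o}(\tau+sx)/2$ and $g=(\tau+s'y)/2$, so that $\E[fg]=\tau^2c_o(s,s')/4$. Since $\B$ knows $O$, Lemma~\ref{lem:dp}(1) gives the remaining hypotheses of Lemma~\ref{lem:sign}.
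\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sign}]
Let $\K$ be the set of $\kappa$ with $\E[fg]\le-\gamma$, and let $\eta=\gamma^2/24$.

\emph{Choosing a forecaster.} Let $s^*$ be the supremum, over efficient predictors $h$ of $V^\B$, of $\limsup_{\kappa\in\K}\score(h;f)$. Choose an efficient predictor $u$, and an infinite $\K'\subseteq\K$, on which $\score(u;f)\ge s^*-\eta^2/3$. Write $u=u^+-u^-$ for its positive and negative parts. Passing to $u^+$ changes the score by $\E[2u^-f+(u^-)^2]\ge-\negl$, so we replace $u$ by $u^+$. Now $u\ge0$, and for every efficient $h$ and all large $\kappa\in\K'$,
\begin{equation}\label{eq:opt}
\score(h;f)\le\score(u;f)+\eta^2 .
\end{equation}
All the inequalities below are for large $\kappa\in\K'$.

For an efficient predictor $k$ of $V^\B$, the score of $\clip(u\pm\eta k)$ is at least $\score(u;f)\pm2\eta\E[k(f-u)]-\eta^2$. So \eqref{eq:opt} gives
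\begin{equation}\label{eq:cal}
|\E[k(f-u)]|\le\eta .
\end{equation}

\emph{The channel.} Let $\A$ output $f$ and let $\B$ output $u$. The correlation is $\rho=\E[fu]$, and \eqref{eq:cal} with $k=u$ gives $|\rho-\|u\|^2|\le\eta$. So $\score(u;f)\le\rho+\eta$. By \eqref{eq:opt}, every efficient predictor of $V^\B$ has score at most $\lambda_\B^2:=\rho+2\eta$ for $f$.

Next, \eqref{eq:cal} with $k=g$ gives $\E[ug]\le-\gamma+\eta$. Let $h$ be an efficient predictor of $V^\A$. Since $u\ge0$ and $\E[h^+g]\ge-\negl$,
\[
\|u-h\|\ge\|u-h^+\|\ge\E[(h^+-u)g]\ge\gamma-2\eta\ge\gamma/2 .
\]
Hence $\score(h;u)=\|u\|^2-\|u-h\|^2$ is at most $\lambda_\A^2:=\rho+\eta-\gamma^2/4$. This quantity is non-negative, as the case $h=0$ shows. Finally,
\[
\lambda_\A\lambda_\B\le(\lambda_\A^2+\lambda_\B^2)/2=\rho-\gamma^2/16 .
\]
Apply Theorem~\ref{thm:comp} on $\K'$, with $u,\lambda_\A,\lambda_\B$ as advice.
\end{proof}

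\subsection{The Inner Product Functionality}

\begin{theorem}\label{thm:ip}
There is a constant $c>0$ such that the following holds. Let $n\le\poly(\kappa)$ and $\eps\ge0$ satisfy $L:=c\,e^{-\eps}\sqrt n\ge1$. Let $\Pi$ be an $(\eps,c)$-CDP protocol on inputs $x,y\in\{\pm1\}^n$, in which $\B$ obtains an output $O$. If $\Pr[|O-\langle x,y\rangle|\le L]\ge0.99$ on uniform inputs, then OT exists.
\end{theorem}

Let $\eta>0$ be a sufficiently small absolute constant, and set
\[
c=\eta^5,\qquad p=\eta^4e^{-\eps},\qquad v=\frac{4p(1-p)}{(1-2p)^2}\ge4p .
\]
Then $L=\eta p\sqrt n$, and so $p^2n\ge\eta^{-2}$.

\begin{protocol}[Inner product to channel]\label{prot:ip}\leavevmode
\begin{enumerate}
\item The parties run $\Pi$ on uniform inputs $x,y$.
\item Each party flips every coordinate of its input independently with probability $p$, and sends the result. Let $\hat x,\hat y$ be these messages divided by $1-2p$.
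\item $\A$ computes $S_\A=\langle x-\hat x,\hat y\rangle$ and $F=\exp(-\mathrm iS_\A/(2v\sqrt n))$.
\item $\B$ computes $S_\B=O-\langle\hat x,y\rangle$ and $G=\exp(\mathrm iS_\B/(2v\sqrt n))$.
\item For a public uniform $\omega\in\{1,\mathrm i\}$, the outputs are $O^\A=\operatorname{Re}(\omega F)$ and $O^\B=\operatorname{Re}(\bar\omega G)$.
\end{enumerate}
\end{protocol}

Write $x_j-\hat x_j=x_j\xi_j$ and $y_j-\hat y_j=y_j\xi'_j$. The variables $\xi_j,\xi'_j$ are independent of each other and of the execution of $\Pi$. Each has mean $0$, variance $v$, and fourth moment at most $v^2/p$. Define
\[
N=\frac{1}{v\sqrt n}\sum_jx_jy_j\xi_j\xi'_j,\qquad W=\frac{S_\B-S_\A}{v\sqrt n}=N+\frac{O-\langle x,y\rangle}{v\sqrt n}.
\]
Then $FG=e^{\mathrm iW/2}$, and
\begin{equation}\label{eq:ip}
\E[N^2]=1,\qquad\E[N^4]\le3+\frac1{p^2n}\le3+\eta^2,\qquad\Pr[|W-N|\le\eta]\ge0.99 .
\end{equation}
Privacy enters only through the following claim.

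\begin{claim}\label{clm:ip}
For every efficient predictor $h$ of either party's view at the end of Step 2, and all large $\kappa$, we have $|\E[hN]|\le8\eta$.
\end{claim}

\begin{proof}[Proof of Theorem~\ref{thm:ip}]
Averaging over $\omega$, the correlation is $\rho=\frac12\E[\cos(W/2)]$. By \eqref{eq:ip} and the inequality $\cos u\ge1-u^2/2$,
\[
\rho\ge\tfrac12\big(1-\tfrac18-0.02-\eta\big)\ge0.427 .
\]

Let $h$ be an efficient predictor of $\A$'s view, and let $h_1,h_{\mathrm i}$ be its restrictions to the two values of $\omega$. With $H=h_1+\mathrm ih_{\mathrm i}$, we have $\score(h;O^\B)=\frac12-\frac12\E|H-G|^2$. The function $h'=\clip(\operatorname{Im}(HF))$ is an efficient predictor of $\A$'s view after Step 2, and
\[
|H-G|=|HF-e^{\mathrm iW/2}|\ge|h'-\sin(W/2)| .
\]
By Cauchy--Schwarz, Claim~\ref{clm:ip}, and the inequality $u\sin(u/2)\ge u^2/2-u^4/48$,
\[
\|h'-\sin(N/2)\|\ge\E\big[N(\sin(N/2)-h')\big]\ge\frac12-\frac{3+\eta^2}{48}-8\eta\ge\frac7{16}-9\eta .
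\]
Replacing $N$ by $W$ changes $(h'-\sin(N/2))^2$ by at most $2\eta$ when $|W-N|\le\eta$, and by at most $4$ otherwise. Hence
\[
\E|H-G|^2\ge(7/16-9\eta)^2-2\eta-0.04\ge0.15,
\]
and $\score(h;O^\B)\le0.425$. The same argument applies to $\B$, with $H=h_1-\mathrm ih_{\mathrm i}$ and the roles of $F$ and $G$ exchanged. Apply Theorem~\ref{thm:comp} with $\lambda_\A^2=\lambda_\B^2=0.425$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:ip}]
By symmetry we consider $\A$. Her view consists of $\xi$ and $U$, where $U$ is her view in $\Pi$ together with $\hat y$.

\emph{One coordinate.} We first show that for every $j$ and every efficient real-valued function $k$ of $U$,
\begin{equation}\label{eq:coord}
\E|k\,\xi'_j|\le6\eta\sqrt v\,\|k\| .
\end{equation}
Assume $\|k\|>0$. Let $\Phi$ be the event that $\B$ flips coordinate $j$, so that $|\xi'_j|\le3\cdot\mathbf 1_\Phi+3p$. Let $D$ be the event that $|k|>\eta\|k\|/\sqrt p$. By Markov's inequality, $\Pr[D]\le p/\eta^2$.

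The pair $(x,\hat y)$ and the other flips of $\B$ are independent of $\Phi$. Once they are fixed, $\Phi$ only selects between two inputs of $\B$ that differ in coordinate $j$. Since $D$ is an efficient test of $U$, privacy gives
\[
\Pr[D\mid\Phi]\le e^\eps\Pr[D\mid\neg\Phi]+c+\negl\le2e^\eps p/\eta^2+c+\negl\le4\eta^2 .
\]
Splitting according to $D$, and using Cauchy--Schwarz on $D$, we obtain
\[
\E[|k|\mathbf 1_\Phi]\le p\cdot\frac{\eta\|k\|}{\sqrt p}+\|k\|\sqrt{4\eta^2p}=3\eta\sqrt p\,\|k\| .
\]
Thus $\E|k\xi'_j|\le(9\eta\sqrt p+3p)\|k\|\le12\eta\sqrt p\,\|k\|$, which implies \eqref{eq:coord}. As the tests are non-uniform, we may apply this to the worst $j$ for each $\kappa$. So the bound holds for all $j$ simultaneously.

\emph{Summing over coordinates.} Let $k_j(U)=\E_\xi[h\,\xi_j]/\sqrt v$. The functions $\xi_j/\sqrt v$ are orthonormal, so Bessel's inequality gives $\sum_jk_j^2\le1$. Hence $\sum_j\|k_j\|\le\sqrt n$. Since $\xi$ is independent of $(U,y,\xi')$,
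\[
|\E[hN]|=\frac1{\sqrt{vn}}\Big|\sum_j\E[k_jx_jy_j\xi'_j]\Big|\le\frac1{\sqrt{vn}}\sum_j\E|k_j\xi'_j| .
\]
The variable $h\xi_j/\sqrt v$ has second moment at most $1$. So averaging it over a suitable hard-wired list of $\lceil n/\eta^2\rceil$ values of $\xi$ gives an efficient $\hat k_j$ with $\|\hat k_j-k_j\|\le\eta/\sqrt n$. Applying \eqref{eq:coord} to $\hat k_j$, and Cauchy--Schwarz to $k_j-\hat k_j$, gives
\[
\E|k_j\xi'_j|\le\sqrt v\,\big(6\eta\|k_j\|+2\eta/\sqrt n\big).
\]
Summing over $j$ proves the claim.
\end{proof}

\paragraph{Tightness.}
The error bound in Theorem~\ref{thm:ip} is optimal up to the constant $c$. For $\eps<2$, the constant output $0$ has error $O(\sqrt n)$ with probability $0.99$. For $\eps\ge2$, run Step 2 of Protocol~\ref{prot:ip} with $p=1/(1+e^{\eps-1})$, and without $\Pi$. Given $\hat x$ and $\hat y$, changing one coordinate of $x$ changes $S_\A$ by $O(1)$. So $\A$ can send $S_\A$ plus Laplace noise of constant scale, for a total privacy loss of $\eps$. Party $\B$ adds $\langle\hat x,y\rangle$ to this message. Apart from the Laplace noise, his error is $\langle x-\hat x,y-\hat y\rangle$, whose standard deviation is $v\sqrt n=O(e^{-\eps}\sqrt n)$.

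\section*{Conclusion and Open Problems}
Theorem~\ref{thm:and} needs constant parameters and yields only non-uniform, infinitely-often OT. These restrictions come from the choice of the forecaster, and it would be interesting to remove them. It also remains open to extend that theorem to larger input domains, and to extend Theorem~\ref{thm:ip} to the low success probabilities for which key agreement is known to follow \cite{HMST}. Finally, we have not optimized the exponent of $1/\gamma$ in Theorem~\ref{thm:main}, and we do not know its correct value.

\appendix
\section{Missing Proofs}\label{sec:app}

\begin{proof}[Proof of Lemma~\ref{lem:dp}]
Let $D_b=\E[D(V)\mid x=b]$. Since $1+\tau=e^\eps(1-\tau)$,
\[
\E[D(V)(\tau+bx)]=\frac{1-\tau}{2}\big(e^\eps D_b-D_{-b}\big)\ge-\frac{(1-\tau)\delta}{2}.
\]
This is item 1. For item 2, let $p_u=\Pr[|h|>u]$ and $e_u=\E[x\operatorname{sign}(h)\mathbf 1_{|h|>u}]$, so that
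\[
\score(h;x)=2\int_0^1(e_u-up_u)\,du .
\]
Trivially $e_u\le p_u$. Applying item 1 to the tests $h>u$ and $h<-u$ gives $e_u\le\tau p_u+(1-\tau)\delta$.

For $u\le\tau$, the second bound yields $e_u-up_u\le\tau-u+(1-\tau)\delta$. For $u>\tau$, average the two bounds with weights $\frac{u-\tau}{1-\tau}$ and $\frac{1-u}{1-\tau}$, which yields $e_u-up_u\le(1-u)\delta$. Integrating,
\[
\score(h;x)\le\tau^2+2\tau(1-\tau)\delta+(1-\tau)^2\delta=\Lambda(\eps,\delta).
\]
If $h$ is efficient, then so are the threshold tests. Choosing the worst threshold for each $\kappa$ shows that a single negligible term works for all $u$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:logratio}]
Fix a party. Let $a$ be its posterior, and let $g$ be the function of Lemma~\ref{lem:gain} for its view given $Z=\pm1$. By Lemma~\ref{lem:gain}(2), $\Var(a)=(1-\rho^2)^2g(\rho)$. Since $P_\rho\ge(1-\rho)P_0$, we have $g(\rho)\le g(0)/(1-\rho)$. Now $g(0)$ is the second moment of the posterior under a uniform prior, so Lemma~\ref{lem:dp} gives $g(0)\le\Lambda(\eps,\delta)$. Therefore
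\[
\rho-\|a\|^2=\rho(1-\rho)-\Var(a)\ge(1-\rho)\big(\rho-(1+\rho)^2\Lambda(\eps,\delta)\big).\qedhere
\]
\end{proof}

\paragraph{The constants quoted in the introduction.}
If $\alpha<1/8$ and $\delta\le\eps^2$, then $(1+\rho)^2\Lambda(\eps,\delta)\le\frac{25}{16}\cdot\frac54\eps^2\le2\eps^2$. So $\alpha\ge2\eps^2$ gives gap at least $3\alpha/4$. If $\delta=0$ and $\eps\to0$, then $\Lambda(\eps,0)=(1+o(1))\eps^2/4$, so $\alpha=(1/8+o(1))\eps^2$ already gives a positive gap. In the other direction, the trivial channel with independent signs of mean $\beta$ has $\alpha=\beta^2/2$ and log-ratio leakage $2\beta+O(\beta^2)$. So the constant $1/8$ cannot be improved.

\end{document}
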